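\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[subsubsection]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nor}{Nor}
\DeclareMathOperator{\cha}{char}
\def\calP{{\mathcal P}}
\def\calO{{\mathcal O}}
\def\calT{{\mathcal T}}
\def\calY{{\mathcal Y}}
\def\bfA{{\mathbf A}}
\def\bfP{{\mathbf P}}
\def\bfZ{{\mathbf Z}}
\def\bfQ{{\mathbf Q}}
\def\bfF{{\mathbf F}}

\begin{document}

\title{Almost Galois distillation and desingularization of arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an integral scheme of generic characteristic zero, separated and of finite type over a quasi-excellent threefold. We prove that $X$ has a regular alteration which is generically a torsor under a finite \'etale nilpotent group scheme whose order involves only residue characteristics of $X$. Over a base of dimension at most two, no extension of the field of constants is needed. This adds a Galois structure to Temkin's $p$-alterations. We prove the same for log smooth reduction of morphisms, and show that there the group scheme cannot be chosen constant. The key step is an explicit distillation theorem, which perturbs Weil restrictions of Kummer towers and does not use Pank's theorem.
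\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

\subsubsection{Galois alterations and $p$-alterations}
De Jong \cite{dJ,dJ1} showed that varieties and arithmetic schemes admit regular alterations, and that these can be taken Galois. His method does not control the Galois group. Gabber \cite[Exp.~X]{ILO} made the degree prime to one given invertible prime. Temkin \cite{Tem17} removed all invertible primes at once: the degree can be a product of primes from the set $\cha(X)$ of non-zero residue characteristics. As pointed out in \cite[\S1.2]{Tem17}, the price is that the Galois structure disappears. Indeed, the fields used there lie in a maximal $\cha(X)$-extension produced by Zorn's lemma, and nothing is known about their normal closures.

\subsubsection{Resolution}
Quasi-excellent (qe) schemes of dimension at most three are resolved by Cossart and Piltant \cite{CP}. For varieties over perfect fields, Perry and Schreieder \cite{PS} recently sketched a resolution theorem in characteristic large with respect to the dimension. They also report an anonymous formalized proof in every positive characteristic. As reported, these results concern neither mixed characteristic nor log smooth reduction of morphisms, and we do not use them. All function fields in this paper have characteristic zero.

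\subsection{Main results}

\subsubsection{Almost Galois extensions}
Let $\calP$ be a set of primes. A finite group is a \emph{$\calP$-group} if the prime divisors of its order lie in $\calP$. We call a finite extension $E/K$ \emph{almost $\calP$-Galois} if there is a finite Galois extension $L/K$, linearly disjoint from $E$, such that $LE/L$ is Galois and its group $\Gamma$ is a nilpotent $\calP$-group. Without the condition on $\Gamma$, these are the almost classically Galois extensions of Greither and Pareigis \cite{GP}.

In this situation $LE/K$ is Galois with group $\Gamma\rtimes\Gal(L/K)$, and $E$ is the fixed field of a complement to $\Gamma$. Hence $\Spec(E)$ is a torsor under a $K$-form of $\Gamma$, and $[E:K]=|\Gamma|$. An alteration of integral schemes is \emph{almost $\calP$-Galois} if its extension of function fields is.

\subsubsection{Absolute desingularization}
Throughout the paper, $T$ is an integral separated noetherian qe scheme with $\dim(T)\le 3$ and $\cha(k(T))=0$. For example, $T$ may be $\Spec(\bfZ)$ or $\Spec(\bfZ_p)$. By a \emph{$T$-variety} we mean an integral scheme which is separated, dominant and of finite type over $T$. We write $K^a$ for an algebraic closure of $K$, and snc for simple normal crossings.

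\begin{theor}\label{absth}
Let $X$ be a $T$-variety and $Z\subsetneq X$ a closed subset. There exists an almost $\cha(X)$-Galois alteration $b\colon X'\to X$ such that $X'$ is regular and $b^{-1}(Z)$ is an snc divisor. In addition, one can achieve the following.

(i) The extension $k(X')/k(X)$ is linearly disjoint from a given finite extension of $k(X)$.

(ii) If $\dim(T)\le 2$, then $k(T)$ has the same algebraic closure in $k(X')$ as in $k(X)$.
\end{theor}

For instance, a $\bfZ_p$-variety with geometrically integral generic fiber has a regular alteration which again has geometrically integral generic fiber, and which is generically a torsor under a form of a finite $p$-group.

\subsubsection{Desingularization of morphisms}
A pair $(X,Z)$ denotes the log scheme with the divisorial log structure. The field $k(S)$ in the next theorem is automatically Hilbertian if it is a number field, if it is transcendental over $k(T)$, or if $\dim(S)\ge 2$.

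\begin{theor}\label{relth}
Let $f\colon X\to S$ be a dominant morphism of $T$-varieties with geometrically integral generic fiber, and let $Z\subsetneq X$ be closed. Assume that $k(S)$ is Hilbertian. Then there exist almost $\cha(S)$-Galois alterations $a\colon S'\to S$ and $b\colon X'\to X$ such that
\begin{itemize}
\item[$(*)$] $S'$ and $X'$ are regular, $f$ lifts to $f'\colon X'\to S'$, and there are snc divisors $W'\subset S'$ and $Z'\supseteq b^{-1}(Z)\cup f'^{-1}(W')$ for which $(X',Z')\to(S',W')$ is log smooth.
\end{itemize}
\end{theor}

The word ``almost'' cannot be deleted here, even if one allows all primes and all solvable groups.

\begin{theor}\label{negth}
Let $p$ be a prime, $n\ge 2$, $S=\Spec(\bfZ_{(p)}[t])$ and $X=\bfP^1_S$. There is a closed subset $Z\subsetneq X$ with the following property. For any alterations $a$ and $b$ with integral sources that satisfy $(*)$, the symmetric group $S_n$ is a subquotient of the Galois group of the normal closure of $k(S')/k(S)$.
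\end{theor}

\begin{rem}
These results fall short of the main goal of the subject, which is resolution in mixed characteristic. They describe the structure of the alteration and do not bound its degree. We also do not know whether the group in Theorem~\ref{absth} can be made constant. Theorem~\ref{negth} only shows that this cannot be done by log smooth reduction of an arbitrary curve fibration.
\end{rem}

\subsection{The method}

\subsubsection{Distillation}
The idea of making a Galois extension $L/K$ tame by an extension of $p$-power degree is due to Temkin. His proof rests on a theorem of Pank and on the compactness of Riemann--Zariski spaces. We give a direct construction.

Assume that $\mu_p\subset L$, and let $F$ be the fixed field of a Sylow $p$-subgroup. Then $L/F$ is a Kummer tower, so it defines a torsor under an iterated wreath product of cyclic groups of order $p$. The Weil restriction of this torsor to $K$ has $p$-power degree, and over each of its points $L$ acquires degree prime to $p$. This restriction is usually disconnected. A general perturbation of the tower makes it connected, while a perturbation that is small at a valuation does not affect the local degrees there. We use finitely many perturbations, arranged so that one of them is small at each $p$-adic valuation.

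The individual tools are classical: Shapiro's construction, generic extensions for wreath products (cf. \cite{Sal}), Krasner's lemma and Hilbert's irreducibility theorem. We prepare them in Section~\ref{hilbsec} and prove the distillation theorem in Section~\ref{distsec}.

\subsubsection{Desingularization}
Section~\ref{desingsec} follows the induction on curve fibrations of de Jong, in the form given to it by Gabber, Illusie and Temkin. The additional point is that almost Galois extensions are not closed under towers. We therefore keep the extensions made at different levels linearly disjoint. Theorem~\ref{negth} is proved in Section~\ref{negsec}.

\section{Hilbert irreducibility and Kummer towers}\label{hilbsec}

\subsection{Hilbertian pairs}

\subsubsection{Definition}
Let $K$ be a field of characteristic zero. By a \emph{cover} we mean a finite \'etale surjection $V\to U$, where $U$ is dense and open in some $\bfA^M_K$ with $M\ge1$, and $V$ is geometrically integral. For $u\in U(K)$, let $K[V_u]$ be the ring of the fiber over $u$.

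Let $K\subseteq\Omega\subseteq K^a$ be a field. We call the pair $(K,\Omega)$ \emph{Hilbertian} if for every cover and every finite extension $N/K$ there is $u\in U(K)$ such that $K[V_u]\otimes_KN\Omega$ is a field.

\begin{lem}\label{pairlem}
(i) If $K$ is a Hilbertian field then $(K,K)$ is a Hilbertian pair. This applies to $K=k(T)$ when $\dim(T)\ge2$.

(ii) For any field $k$ of characteristic zero, the pair $(k(t),k^a(t))$ is Hilbertian.
\end{lem}
\begin{proof}
A Hilbert subset of $N^M$ contains a Hilbert subset of $K^M$ by \cite[Corollary~12.2.3]{FJ}. By Weissauer's theorem \cite[Theorem~15.4.6]{FJ}, the fraction field of a Krull domain of dimension at least two is Hilbertian. This gives (i).

In (ii), the field $N\Omega$ is finite over $k^a(t)$. So the integral scheme $V\otimes_KN\Omega$ spreads out to an integral $k^a$-variety which is finite \'etale over a dense open subset of $\bfA^{1+M}_{k^a}$, with coordinates $(t,u)$. By Bertini's theorem \cite[Th\'eor\`eme~6.10]{Jou}, the preimage of a general line is irreducible. Since $k$ is infinite, this holds for some line $u=\alpha+\beta t$ with $\alpha,\beta\in k^M$. The point $\alpha+\beta t\in K^M$ is then as required.
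\end{proof}

\subsubsection{Finitely many perturbations}
The next lemma replaces a compactness argument on the space of valuations.

\begin{lem}\label{pointslem}
Let $(K,\Omega)$ be a Hilbertian pair and let $V\to U\subseteq\bfA^M_K$ be a cover that becomes Galois over $K^a$. Let $N/K$ be finite, $u^*\in K^M$ and $c\in K^\times$. Then there exist $u_0,\dots,u_M\in U(K)$ such that

(i) $K[V_{u_0}]\otimes_K\dots\otimes_KK[V_{u_M}]\otimes_KN\Omega$ is a field;

(ii) for every valuation ring $\calO$ of $K$, one of the $u_j$ lies in $u^*+c\,\calO^M$.
\end{lem}
\begin{proof}
Let $A_j$ be the chart $t_j\neq0$ of $\bfP^M_K$. For $n_j\in\bfZ^M$, consider the isomorphism
$$\phi_j\colon A_j\to\bfA^M_K,\qquad \phi_j(t)=u^*+c\bigl(n_j+(t_i/t_j)_{i\ne j}\bigr).$$
Pulling $V$ back along $\phi_j$ gives a finite Galois extension $\Phi_j$ of $K^a(\bfP^M)$. It is unramified over $\phi_j^{-1}(U)$.

We choose $n_0,\dots,n_M$ successively. The compositum $\Phi_0\cdots\Phi_{j-1}$ ramifies at finitely many prime divisors of $A_j\otimes K^a$. Pick a closed point on each of them. The requirement that $\phi_j$ map these points into $U$ is a non-empty Zariski open condition on $n_j$, so it holds for some $n_j\in\bfZ^M$. For this choice, $\Phi_j\cap\Phi_0\cdots\Phi_{j-1}$ is unramified at all prime divisors of $A_j\otimes K^a$. By purity of the branch locus, and since affine space is simply connected in characteristic zero, this intersection is the trivial extension.

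The $\Phi_j$ are Galois, so they are linearly disjoint. In other words, the fiber product of the pullbacks of $V$ over $\bigcap_j\phi_j^{-1}(U)\subseteq A_0$ is geometrically integral, and hence is a cover. The Hilbertian property gives a $K$-point $t$ such that the points $u_j=\phi_j(t)$ satisfy (i). For (ii), choose $j$ such that $t_j$ has maximal absolute value with respect to $\calO$.
\end{proof}

\subsection{The generic Kummer tower}

\subsubsection{The parameter space}\label{towersec}
Let $F$ be a field of characteristic zero containing a primitive $p$-th root of unity $\zeta$, and let $r\ge1$. Let $A$ be the affine space over $F$ of tuples $u=(f_1,\dots,f_r)$, where $f_i$ is a polynomial in $x_1,\dots,x_{i-1}$ of degree less than $p$ in each variable. Its dimension is $m=1+p+\dots+p^{r-1}$. The equations
$$x_i^p=f_i(x_1,\dots,x_{i-1}),\qquad 1\le i\le r,$$
define a finite free morphism $\calY\to A$ of degree $p^r$. It is \'etale over the complement $A^\circ$ of the image of $\{x_1\cdots x_r=0\}$. By Kummer theory, every Galois extension of $F$ of degree $p^r$ is the fiber of $\calY$ over a point of $A^\circ(F)$.

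\begin{lem}\label{wreathlem}
There are a finite $p$-group $Q$ and a $Q$-torsor $\calT\to A^\circ$ such that $\calT$ is geometrically integral and $\calY\times_A\calT$ is a disjoint union of copies of $\calT$.
\end{lem}
\begin{proof}
Let $\calT$ parametrize a point of $A^\circ$ together with a labeling $w\mapsto x(w)$ of the fiber of $\calY$ by $w\in(\bfZ/p)^r$ which has the form
\begin{equation}\label{labeleq}
x_i(w)=\zeta^{w_i}\,y_{i,w_1,\dots,w_{i-1}}.
\end{equation}
Thus one chooses a $p$-th root at each vertex of the tree of solutions. Let $Q$ be the group of permutations of $(\bfZ/p)^r$ of the form $w_i\mapsto w_i+g_i(w_1,\dots,w_{i-1})$, with arbitrary functions $g_i$. It has order $p^m$ and acts simply transitively on the labelings of each geometric fiber. So $\calT$ is a $Q$-torsor, and it splits $\calY$ by construction.

Conversely, take any $m$ units $y_{i,w_1,\dots,w_{i-1}}$ in an $F$-algebra and define $x(w)$ by \eqref{labeleq}. Lagrange interpolation, applied one variable at a time, shows that there is a unique polynomial $f_i$ of degree less than $p$ in each variable such that
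$$f_i(x_1(w),\dots,x_{i-1}(w))=y_{i,w_1,\dots,w_{i-1}}^p\quad\text{for all }w.$$
Hence the $y$'s identify $\calT$ with a split torus of dimension $m$.
\end{proof}

\section{Almost Galois distillation}\label{distsec}

\subsection{Perturbing a Sylow tower}

\subsubsection{The cover}\label{coversec}
Let $L/K$ be a finite Galois extension of characteristic zero with group $G$. Let $p$ be a prime dividing $|G|$, and assume that $\mu_p\subset L$. Fix a Sylow $p$-subgroup $P\subseteq G$ of order $d=p^r$, and set $F=L^P$. The degree $[F(\mu_p):F]$ divides both $d$ and $p-1$, so $\mu_p\subset F$. We use the notation of \S\ref{towersec}, and choose $u^*\in A^\circ(F)$ whose fiber is $\Spec(L)$.

Let $V\to U$ be the Weil restriction of $\calT\to A^\circ$ from $F$ to $K$. A basis of $F/K$ identifies $A(F)$ with $K^M$, and $U$ with an open subset of $\bfA^M_K$. Over $L$, the morphism $V\to U$ is the product of the conjugates of $\calT\to A^\circ$. Therefore it is a cover, and over $L$ it is a torsor under the constant $p$-group $Q^{[F:K]}$.

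\begin{prop}\label{localprop}
There is a finite set $C\subset K^\times$ with the following property. For every valuation ring $\calO$ of $K$ of residue characteristic $p$, there is $c\in C$ for which the following holds. If $u\in U(K)\cap(u^*+c\,\calO^M)$ and $V_u$ has a point over a finite extension $E/K$, then the decomposition group in $\Gal(LE/E)$ of every valuation over $\calO$ has order prime to $p$.
\end{prop}
\begin{proof}
Choose a polynomial $\theta\in F[x_1,\dots,x_r]$ whose image in $L$ generates $L/F$. Let $R(u,X)$ be the characteristic polynomial of $\theta$ with respect to $\calY\to A$. Then $R(u^*,X)$ has $d$ distinct roots $\alpha_1,\dots,\alpha_d$, and they generate $L/F$. For $s\in K^M$ write
$$R(u^*+s,X)-R(u^*,X)=\sum_{\nu\neq0,\ i<d}a_{\nu,i}\,s^\nu X^i,\qquad a_{\nu,i}\in F.$$
Let $\Sigma\subset L$ be a finite $G$-stable set containing all $a_{\nu,i}$, all $\alpha_i$, and all $(\alpha_i-\alpha_j)^{-1}$ for $i\ne j$. Let $B\subset K^\times$ be the set of non-zero coefficients of $\prod_{a\in\Sigma}(X-a)$; it contains $1$. Set
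$$C=\{p\,b^{-2d}\mid b\in B\}.$$

Given $\calO$, choose $b\in B$ of maximal absolute value $\mu\ge1$, and take $c=pb^{-2d}$. Thus $|c|<\mu^{-2d}$. Fix any extension of the valuation to $K^a$. The elements of $\Sigma$ are roots of a monic polynomial with coefficients bounded by $\mu$, so they are bounded by $\mu$.

Let $u$ and $E$ be as in the statement. Let $\sigma\in\Gal(K^a/E)$ preserve the valuation, and assume that $\sigma|_L$ has $p$-power order. We must show that $\sigma|_L=1$. By Sylow's theorem, $\sigma$ fixes $\tau F$ for some $\tau\in G$. Apply $\tau$ to the coefficients of $R(u^*,X)$ and $R(u,X)$, and call the resulting polynomials $R^*$ and $R'$.

An $E$-point of $V_u$ is an $F\otimes_KE$-point of $\calT$ over $u$. Mapping it to the field $(\tau F)E$ and using Lemma~\ref{wreathlem}, we see that $R'$ splits over $(\tau F)E$. So $\sigma$ fixes every root of $R'$.

Let $\alpha$ be a root of $R^*$. It lies in $\Sigma$, as do the elements $\tau a_{\nu,i}$. Therefore
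$$|R'(\alpha)|=|R'(\alpha)-R^*(\alpha)|\le|c|\mu^d<\mu^{-d}.$$
Since $R'$ is monic of degree $d$, it has a root $\beta$ with $|\alpha-\beta|<\mu^{-1}$. Applying $\sigma$ gives $|\sigma\alpha-\beta|<\mu^{-1}$, and so $|\sigma\alpha-\alpha|<\mu^{-1}$. But $\sigma\alpha$ is also a root of $R^*$, and distinct roots are at distance at least $\mu^{-1}$. Hence $\sigma\alpha=\alpha$. The roots of $R^*$ generate $L$ over $\tau F$, so $\sigma|_L=1$.
\end{proof}

\subsection{The distillation theorem}

\begin{theor}\label{distth}
Let $(K,\Omega)$ be a Hilbertian pair, $N/K$ a finite Galois extension and $\calP$ a set of primes. There exist a finite Galois extension $L/K$ containing $N$ and a finite extension $E/K$ such that

(i) $E$ is linearly disjoint from $L\Omega$ over $K$;

(ii) $LE/L$ is Galois, and its group is a nilpotent $\calP$-group;

(iii) for every $p\in\calP$ and every valuation of $NE$ of residue characteristic $p$, the decomposition group in $\Gal(NE/E)$ has order prime to $p$.
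\end{theor}
\begin{proof}
Only the primes dividing $[N:K]$ matter in (iii), so we can assume that all primes of $\calP$ divide this degree. Let $L$ be obtained from $N$ by adjoining $\mu_p$ for all $p\in\calP$. For each $p\in\calP$, Section~\ref{coversec} and Proposition~\ref{localprop} provide a cover, a point $u^*$ and a finite set $C_p$.

We run through the finitely many pairs $(p,c)$ with $c\in C_p$. For each of them we apply Lemma~\ref{pointslem}, taking as the finite extension the compositum of $L$ and the fields already constructed. Let $E_{p,c}$ be the tensor product of the $M+1$ fiber rings so obtained, and let $E$ be the tensor product of all $E_{p,c}$. By construction, $E\otimes_KL\Omega$ is a field, which proves (i).

Each fiber becomes a torsor under a constant $p$-group over $L$. So $\Spec(E\otimes_KL)$ is a connected torsor under a product of $p$-groups with $p\in\calP$, which proves (ii).

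Finally, consider a valuation of residue characteristic $p\in\calP$, and let $\calO$ be its ring in $K$. Take $c\in C_p$ as in Proposition~\ref{localprop}. By Lemma~\ref{pointslem}(ii), one of the fibers used to form $E_{p,c}$ lies over a point of $u^*+c\,\calO^M$. This fiber has an $E$-point, so the proposition gives (iii).
\end{proof}

\begin{rem}\label{persistrem}
Property (iii) persists when $E$ is replaced by a larger field, since decomposition groups can only shrink. It implies that the extension is tame at every valuation whose residue characteristic lies in $\calP\cup\{0\}$.
\end{rem}

\section{Desingularization by almost Galois alterations}\label{desingsec}

\subsection{Results from the literature}\label{toolsec}
We use the following known results. All schemes in them are noetherian, separated and qe. An action of a finite group is \emph{tame} if the order of the inertia group at each point is invertible at that point.

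\begin{itemize}
\item[(R)] \emph{Resolution in dimension three} (\cite[Theorem~1.1]{CP}, together with the embedded resolution of surfaces in \cite{CJS}). If $Y$ is integral of dimension at most three and $Z\subsetneq Y$ is closed, then $Y$ has a regular modification on which the preimage of $Z$ is an snc divisor.

\item[(S)] \emph{Stable modification} \cite[\S1]{Tem10}. Let $B$ be integral, let $Y\to B$ be a flat relative curve with smooth generic fiber, and let $D\subset Y$ be finite, flat and generically \'etale over $B$. After an alteration of $B$, the pair $(Y,D)$ has a stable modification. This is a semistable multipointed curve which is projective over $Y$ and has the same generic fiber. It is compatible with dominant base changes, and over a normal base it is unique up to a unique isomorphism.

\item[(A)] \emph{Abhyankar's lemma} \cite[Exp.~XIII, \S5]{SGA1}. Let $B$ be regular and $W$ an snc divisor. A normal Galois covering of $B$ which is \'etale off $W$ and tame at the generic points of $W$ is Kummer \'etale over $(B,W)$. In particular, it is log regular and the Galois action on it is tame.

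\item[(G)] \emph{Gabber's modification theorem} \cite[Exp.~X, Theorem~1.1]{ILO}. Let $(Y,Z)\to(B,W)$ be a log smooth morphism of log regular pairs. Let a finite group $G$ act tamely on $(Y,Z)$ over $B$, and freely off $Z$. Then there is an equivariant projective modification $Y_1\to Y$, with $Z_1$ the preimage of $Z$, such that $(Y_1/G,Z_1/G)$ is log smooth over $(B,W)$, provided that every orbit in $Y_1$ lies in an affine open subset.

\item[(M)] \emph{Monoidal desingularization} \cite[Exp.~VIII, \S3.4]{ILO}. A log regular pair has a log \'etale modification which is regular with snc boundary.
\end{itemize}

\subsection{Relative curves}
The following lemma is contained in the arguments of \cite[Exp.~X, Theorem~3.4]{ILO} and \cite[\S4.2]{Tem17}. We include the proof because we need to know exactly which base changes suffice. We write $\Nor_N(B)$ for the normalization of $B$ in $N$.

\begin{lem}\label{curvelem}
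Let $Y\to B$ be a proper dominant morphism of $T$-varieties whose generic fiber is a smooth geometrically connected curve, and let $Z\subsetneq Y$ be closed. There exist a finite Galois extension $N/k(B)$, a modification $B^+\to B$ and a closed subset $W\subsetneq B^+$ with the following property.

Let $B'\to B^+$ be an alteration with $B'$ regular and integral. Let $W'\subset B'$ be an snc divisor containing the preimage of $W$, and assume that $Nk(B')/k(B')$ is tame at the generic points of $W'$. Then $Y$ has a regular alteration $Y'$ over $B'$, with function field $k(Y)\otimes_{k(B)}k(B')$, and there is an snc divisor $Z'\subset Y'$ containing the preimages of $Z$ and $W'$ such that $(Y',Z')\to(B',W')$ is log smooth.
\end{lem}
\begin{proof}
Let $D$ be the reduced closure of the generic fiber of $Z$. By flattening \cite{RG}, after modifying $B$ and taking strict transforms we can assume that $Y$ and $D$ are flat over $B$. By (S), the pair acquires a stable modification $(C,D_C)$ over an alteration $\overline B\to B$. Enlarging $\overline B$, we can assume that $N=k(\overline B)$ is Galois over $k(B)$. Flattening again, we can assume that $\overline B=\Nor_N(B^+)$ for a modification $B^+$ of $B$. Choose $W$ such that, over its complement, $\overline B\to B^+$ is \'etale, $C$ is smooth, and the preimage of $Z$ in $C$ lies in $D_C$.

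Given $(B',W')$, set $\overline B{}'=\Nor_{Nk(B')}(B')$, and let $G$ be its Galois group over $B'$. By (A), it is Kummer \'etale over $(B',W')$ and $G$ acts tamely on it. The curve $C'=C\times_{\overline B}\overline B{}'$ is semistable, and it is smooth off $W'$. Take as its boundary the union of the preimages of $D_C$ and $W'$. Then $C'$ is log smooth over $\overline B{}'$ by \cite[Exp.~VI, 1.9]{ILO}, and hence over $(B',W')$.

By the uniqueness in (S), the action of $G$ on $Y\times_B\overline B{}'$ lifts to $C'$. Since $C'\to\overline B{}'$ is equivariant, the lifted action is tame, and it is free off $W'$. Any equivariant projective modification of $C'$ is projective over $Y\times_BB'$, on which $G$ acts trivially. So its orbits lie in affine open subsets. Thus (G) gives a modification of $Y\times_BB'$ that is log smooth over $(B',W')$. Its boundary contains the preimages of $Z$ and $W'$. Applying (M) finishes the proof.
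\end{proof}

\subsection{Towers of fields}

\subsubsection{The setting}\label{flagsec}
Let $(K_0,\Omega_0)$ be a Hilbertian pair, and let $F/K_0$ be a finitely generated extension with transcendence basis $t_1,\dots,t_e$. All fields below lie in $F^a$. Set $K_i=K_0(t_1,\dots,t_i)$, and let $F_i$ be the algebraic closure of $K_i$ in $F$. For $i\ge1$ set $\Omega_i=K_{i-1}^a(t_i)$. The pairs $(K_i,\Omega_i)$ are Hilbertian by Lemma~\ref{pairlem}(ii).

\begin{lem}\label{fieldlem}
For $0\le i\le e$, let $L_i/K_i$ be a finite Galois extension containing $F_i$, and let $E_i/K_i$ be a finite extension. Assume that

(a) $E_i$ is linearly disjoint from $L_i\Omega_i$ over $K_i$;

(b) $L_iE_i/L_i$ is Galois, and its group $\Gamma_i$ is a nilpotent $\calP$-group;

(c) for $i<e$, the field $L_i$ contains the algebraic closure of $K_i$ in $L_{i+1}$.

Then, for each $j$, the extension $F_jE_0\cdots E_j/F_j$ is almost $\calP$-Galois and linearly disjoint from $L_j\Omega_0$.
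\end{lem}
\begin{proof}
We use the following standard fact. If $M/K$ is an extension of fields of characteristic zero, and an algebraic extension $A/K$ contains the algebraic closure of $K$ in $M$, then $MA/A$ is a regular extension. Together with (c) and descending induction on $i$, this shows that $L_iL_{i+1}\cdots L_j$ is regular over $L_i$.

Set $L=L_0\cdots L_j$; it is a finite Galois extension of $F_j$. For $i\le j$ put
$$A_i=L_0\cdots L_i\,\Omega_0\,E_0\cdots E_{i-1}.$$
Then $A_i\subseteq L_i\Omega_i$, and $L\Omega_0E_0\cdots E_{i-1}$ is regular over $A_i$. By (a), the field $E_i$ is linearly disjoint from $A_i$ over $K_i$, and hence also from $L\Omega_0E_0\cdots E_{i-1}$.

Writing $E=E_0\cdots E_j$, we obtain $[L\Omega_0E:L\Omega_0]=\prod_{i\le j}[E_i:K_i]$. The degree $[F_jE:F_j]$ cannot exceed this product. So $F_jE$ is linearly disjoint from $L\Omega_0$ over $F_j$. By (b), the extension $LE/L$ is Galois with group $\prod_{i\le j}\Gamma_i$.
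\end{proof}

\subsection{The main construction}
A \emph{model} of a finitely generated extension of $k(T)$ is a proper $T$-variety with that function field.

\begin{prop}\label{mainprop}
In the setting of \S\ref{flagsec}, assume that $K_0=k(T)$ and set $\calP=\cha(T)$. Let $X_i$ be a model of $F_i$ for each $i$, let $Z\subsetneq X_e$ be closed, and let $M/F$ be finite. Then there exist regular almost $\calP$-Galois alterations $X'_i\to X_i$ and snc divisors $Z'_i\subset X'_i$ such that

(i) there are log smooth morphisms $(X'_{i+1},Z'_{i+1})\to(X'_i,Z'_i)$ compatible with the inclusions $F_i\subseteq F_{i+1}$;

(ii) $Z'_e$ contains the preimage of $Z$;

(iii) $k(X'_e)$ is linearly disjoint from $M\Omega_0$ over $F$.
\end{prop}
\begin{proof}
Step 1. \emph{Choice of the fields.} By descending induction, we construct fields $L_i$ and $E_i$ as in Lemma~\ref{fieldlem}, a model $Y_i$ of $F_iE_i$ dominating $X_i$, and a closed subset $Z_i\subsetneq Y_i$. To start, let $L_e$ be the normal closure of $M/K_e$, and set $E_e=K_e$, $Y_e=X_e$ and $Z_e=Z$.

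Assume that the level $i+1$ has been constructed. By (a), the field $F_{i+1}E_{i+1}$ is linearly disjoint from $F_{i+1}K_i^a$ over $F_{i+1}$. So $F_i$ is algebraically closed in $F_{i+1}E_{i+1}$. Replace $Y_{i+1}$ by the normalized graph of the rational map $Y_{i+1}\dashrightarrow X_i$, and $Z_{i+1}$ by its preimage. The generic fiber of $Y_{i+1}\to X_i$ is now a smooth geometrically connected curve. Lemma~\ref{curvelem} provides a Galois extension $N_i/F_i$, a modification $X_i^+\to X_i$ and a closed subset $W_i\subsetneq X_i^+$.

Choose a finite Galois extension of $K_i$ that contains $N_i$ and the algebraic closure of $K_i$ in $L_{i+1}$. Apply Theorem~\ref{distth} to this extension and to the pair $(K_i,\Omega_i)$. We obtain fields $L_i$ and $E_i$ satisfying (a), (b) and (c). Set $Y_i=\Nor_{F_iE_i}(X_i^+)$, and let $Z_i$ be the preimage of $W_i$.

Step 2. \emph{Choice of the models.} By ascending induction, we construct regular alterations $X'_i\to Y_i$ with function fields $F_iE_0\cdots E_i$, and snc divisors $Z'_i$ containing the preimages of $Z_i$. Since $Y_0$ is an alteration of $T$, it has dimension at most three, and (R) provides $(X'_0,Z'_0)$.

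Assume that $(X'_i,Z'_i)$ is given. Its function field contains $E_i$, and its residue characteristics lie in $\calP\cup\{0\}$. By Remark~\ref{persistrem}, the extension $N_ik(X'_i)/k(X'_i)$ is tame at the generic points of $Z'_i$. So Lemma~\ref{curvelem} applies to the alteration $X'_i\to X_i^+$. It produces a pair $(X'_{i+1},Z'_{i+1})$ which is log smooth over $(X'_i,Z'_i)$ and has function field $F_{i+1}E_0\cdots E_{i+1}$.

This gives (i) and (ii). The almost Galois property and (iii) follow from Lemma~\ref{fieldlem}.
\end{proof}

\subsection{Proofs of the main theorems}

\subsubsection{Shrinking the base}\label{shrinksec}
Let $Y$ be a $T$-variety. Its image contains a dense open subset $T_0\subseteq T$. If $p\in\cha(T)\setminus\cha(Y)$, then the non-empty divisor $p=0$ lies in $T\setminus T_0$, so it contains an irreducible component of $T\setminus T_0$. Hence there are only finitely many such primes. Inverting them, we can assume that $\cha(T)=\cha(Y)$.

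\subsubsection{Proof of Theorem~\ref{absth}}
By \S\ref{shrinksec} we can assume that $\cha(T)=\cha(X)$. By Nagata's compactification theorem we can assume that $X$ is proper over $T$. Blowing up $Z$, we can also assume that $Z$ is the support of a Cartier divisor. It then suffices to make $b^{-1}(Z)$ lie in an snc divisor.

If $k(X)/k(T)$ is algebraic, the theorem follows from (R). So assume that this extension is transcendental. If $\dim(T)=3$, we use the Hilbertian pair $(k(T),k(T))$. If $\dim(T)\le2$, we choose a transcendental element $t\in k(X)$ and modify $X$ so that $t$ defines a morphism to $\bfP^1_T$. We then take $\bfP^1_T$ as the new base, with the Hilbertian pair $(k(T)(t),k(T)^a(t))$.

In both cases, apply Proposition~\ref{mainprop} with $X_e=X$, with arbitrary models at the other levels, and with $M$ the given finite extension. Take $X'=X'_e$. Both additional assertions of the theorem follow from Proposition~\ref{mainprop}(iii). \qed

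\subsubsection{Proof of Theorem~\ref{relth}}
If $k(S)/k(T)$ is algebraic, we replace $T$ by $S$, whose function field is Hilbertian by assumption. In all cases we can assume that $\cha(T)=\cha(S)$. Compactifying, we can also assume that $S$ and $X$ are proper over $T$. If $k(S)/k(T)$ is transcendental and $\dim(T)\le 2$, we pass to the base $\bfP^1_T$ as above, using an element $t\in k(S)$. Now $k(T)$ is the first member of a Hilbertian pair.

Choose a transcendence basis $t_1,\dots,t_j$ of $k(S)/k(T)$, and extend it to a transcendence basis $t_1,\dots,t_e$ of $F=k(X)$. The generic fiber of $f$ is geometrically integral, so $F_j=k(S)$. Apply Proposition~\ref{mainprop} with $X_j=S$ and $X_e=X$. The composed morphism $(X'_e,Z'_e)\to(X'_j,Z'_j)$ is log smooth. It is compatible with $f$ at the generic point, and hence everywhere because $S$ is separated. \qed

\section{The twist cannot be removed}\label{negsec}

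\subsection{The example}

\subsubsection{The extension}
Let $K=\bfQ(t)$. Fix an extension $v$ to $K^a$ of the $p$-adic Gauss valuation; it has a center on $S=\Spec(\bfZ_{(p)}[t])$. By Hilbert's irreducibility theorem, there is a monic polynomial over $\bfF_p[t]$ of degree $n$ which is separable with Galois group $S_n$ over $\bfF_p(t)$. Lift it to a monic polynomial over $\bfZ[t]$, and let $\theta_1,\dots,\theta_n$ be the roots of the lift. Let $\zeta$ be a primitive $p$-th root of unity, set $\pi=\zeta-1$, and define
$$N=K(\zeta,\theta_1,\dots,\theta_n,y_1,\dots,y_n),\qquad y_i^p=1+\pi\theta_i.$$
The extension $N/K$ is Galois. Let $Z\subset\bfP^1_S$ be the closure of a closed point of $\bfP^1_K$ with residue field $N$.

\subsubsection{Wild characters}\label{charsec}
Let $\Delta\subseteq\Gal(K^a/K(\zeta))$ be the decomposition group of $v$, and let $I\subseteq\Delta$ be the wild inertia group. The extension $K(\zeta,\theta_1,\dots,\theta_n)/K(\zeta)$ is unramified at $v$, and $\Delta$ acts on the $\theta_i$ through the whole group $S_n$. Define characters
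$$\chi_i\colon I\to\mu_p,\qquad\chi_i(w)=w(y_i)/y_i.$$
For $\sigma\in\Delta$ we have $\chi_i(\sigma^{-1}w\sigma)=\chi_{\sigma(i)}(w)$.

These characters are pairwise distinct. Indeed, for $i\ne j$ we have $(y_i/y_j)^p=1+\pi\varepsilon$, where $\varepsilon$ is a unit and $\pi$ is a uniformizer of $K(\zeta,\theta_1,\dots,\theta_n)$. Hence $y_i/y_j-1$ is a root of an Eisenstein polynomial of degree $p$, and so it is moved by $I$.

\subsection{Proof of Theorem~\ref{negth}}
Assume that $(*)$ holds, and embed $K'=k(S')$ into $K^a$.

\subsubsection{Tameness}
We claim that $I\cap\Gal(K^a/K')$ acts trivially on $N$. The generic fiber of $f'$ is finite over $\bfP^1_{K'}$. So $Z'$ has a component $D$ that dominates both $Z$ and $S'$, and $k(D)$ contains a copy of $N$. Give $D$ the log structure defined by the other components of $Z'$. Since $D$ is horizontal, its equation can be erased from a chart of $f'$. This shows that $D$ is log smooth over $(S',W')$, and since it is generically finite, it is log \'etale.

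Therefore $k(D)/K'$ is unramified over $S'\setminus W'$ and tame at the generic points of $W'$. The same holds for its Galois subextension $NK'/K'$. By (A), the group $\Gal(NK'/K')$ acts tamely on $\Nor_{NK'}(S')$. The valuation $v$ has a center on this scheme, and its inertia group lies in the inertia group of that center. So it has order prime to $p$, and the claim follows.

\subsubsection{The Galois group}
Let $M$ be the normal closure of $K'/K$, and set $H=\Delta\cap\Gal(K^a/M)$. Both $H$ and $I$ are normal in $\Delta$. For $\sigma\in H$ and $w\in I$, the commutator $w^{-1}\sigma^{-1}w\sigma$ therefore lies in $H\cap I$, so it acts trivially on $N$. It follows that $\chi_{\sigma(i)}=\chi_i$ for all $i$. By \S\ref{charsec}, the element $\sigma$ fixes every $\theta_i$.

Thus the surjection $\Delta\to S_n$ factors through $\Delta/H$, which is a subgroup of $\Gal(M/K)$. \qed

\begin{thebibliography}{Tem17}

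\bibitem[CJS]{CJS} V.~Cossart, U.~Jannsen and S.~Saito, \emph{Desingularization: invariants and strategy. Application to dimension 2}, Lecture Notes in Math. 2270, Springer, 2020.

\bibitem[CP]{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019), 268--535.

\bibitem[dJ96]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996), 51--93.

\bibitem[dJ97]{dJ1} A.~J.~de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier 47 (1997), 599--621.

\bibitem[FJ]{FJ} M.~Fried and M.~Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.

\bibitem[GP]{GP} C.~Greither and B.~Pareigis, \emph{Hopf Galois theory for separable field extensions}, J. Algebra 106 (1987), 239--258.

\bibitem[ILO]{ILO} L.~Illusie, Y.~Laszlo and F.~Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014). Expos\'es VIII and X are by L.~Illusie and M.~Temkin.

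\bibitem[Jou]{Jou} J.-P.~Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progress in Math. 42, Birkh\"auser, 1983.

\bibitem[PS]{PS} A.~Perry and S.~Schreieder, \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[RG]{RG} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971), 1--89.

\bibitem[Sal]{Sal} D.~Saltman, \emph{Generic Galois extensions and problems in field theory}, Adv. Math. 43 (1982), 250--283.

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Tem10]{Tem10} M.~Temkin, \emph{Stable modification of relative curves}, J. Algebraic Geom. 19 (2010), 603--677.

\bibitem[Tem17]{Tem17} M.~Temkin, \emph{Tame distillation and desingularization by $p$-alterations}, Ann. of Math. (2) 186 (2017), 97--126.

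\end{thebibliography}

\end{document}
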